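\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{theorem}[thm]{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{definition}[thm]{Definition}
\newtheorem{example}[thm]{Example}

\DeclareMathOperator\Hom{Hom}
\DeclareMathOperator\Ext{Ext}
\DeclareMathOperator\Ind{Ind}
\DeclareMathOperator\Aut{Aut}
\DeclareMathOperator\GL{GL}
\DeclareMathOperator\Mat{M}
\DeclareMathOperator\rank{rank}
\DeclareMathOperator\Fitt{Fitt}
\newcommand\Z{\mathbb Z}
\newcommand\hG{\widehat\Gamma}
\newcommand\hN{\widehat N}
\newcommand\Part[2]{\medskip\noindent{\bf Part~#1.} {\em #2}}
\renewcommand{\theenumi}{\alph{enumi}}

\begin{document}

\title{A Kurosh theorem for profinite completions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
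We prove the Kurosh subgroup theorem for every closed subgroup of a free
profinite product that is the profinite completion of a finitely generated
group. It follows that a finitely generated residually finite group is a free
product if and only if its completion is a free profinite product. Its finite
quotients determine its number of ends and the completions of its Grushko
factors.
\end{abstract}

\maketitle

\section{Introduction}

Kurosh proved that a subgroup of a free product is the free product of a free
group and of subgroups of conjugates of the factors. For closed subgroups of
free profinite products this is false. Herfort and Ribes \cite{HR} list the
possible solvable subgroups, and Guralnick and Haran \cite{GH} show that the
infinite Frobenius groups on that list do occur. Prosolvable subgroups are
described by Pop \cite{Po} and Zalesskii \cite{Za}. For general closed
subgroups there is Haran's relative projectivity \cite{Ha}, which gives no
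decomposition.

One may ask whether this failure can happen to the profinite completion $\hG$
of a finitely generated residually finite group $\Gamma$. The basic case is the
following: if $\hG$ is a nontrivial free profinite product, must $\Gamma$ be a
nontrivial free product? The answer is known to be positive for closed
orientable $3$-manifold groups \cite{WZ} and for virtually free groups
\cite{BPZ}. Recently Jaikin-Zapirain, Souza and Zalesskii \cite{JSZ} proved it
for subgroup separable fundamental groups of graphs of virtually free groups
with virtually cyclic edge groups.

We settle both questions with no assumption on the structure of $\Gamma$. Our
main result (Theorem~\ref{main}) is this:

\begin{quote}\em
Let $\Gamma$ be a finitely generated residually finite group. If $\hG$ acts on
a profinite tree with trivial edge stabilizers and no fixed vertex, then
$\Gamma$ is infinite cyclic or a nontrivial free product.
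\end{quote}

\noindent
It has the following consequences
(Corollaries~\ref{kurosh}--\ref{projective}).
\begin{enumerate}
\item
The Kurosh theorem holds for every closed subgroup of a free profinite product
that is the completion of a finitely generated group.
\item
$\Gamma$ is a nontrivial free product if and only if $\hG$ is a nontrivial free
profinite product.
\item
$\hG$ determines the number of ends of $\Gamma$, the completions of the factors
in its Grushko decomposition, and the rank of the free part. Hence a free
product of two profinitely rigid groups is profinitely rigid.
\item
If $\hG$ is projective, then $\Gamma$ is free.
\end{enumerate}
The last item is the special case of a free action. It includes Remeslennikov's
question on the finite quotients of free groups (see \cite[Section~1]{JSZ}).

The difficulty is that the vertex stabilizers are arbitrary profinite groups,
and a priori they need not meet $\Gamma$. So we cannot divide $\Gamma$ by them.
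Instead we attach to every finitely generated group $N$ a characteristic
quotient $N/R(N)$, defined by Schreier's index formula with twisted
coefficients. The main step is to prove that this quotient is always free
(Theorem~\ref{free quotient}). Applied to subgroups of finite index, it yields
characteristic quotients of $\Gamma$ that are free products and that converge
to $\Gamma$.

Besides classical material, the proof uses the work of Kielak and
Jaikin-Zapirain on division rings (Theorem~\ref{division ring}), Linton's
description of free-by-cyclic groups \cite{Li}, the local connectivity of
boundaries of one-ended hyperbolic groups, and the shortening argument over
free products (Theorem~\ref{shortening}). Division rings were applied to the
finite quotients of free groups in \cite{J2}. The idea of finding
free-by-cyclic subgroups of finite index by these methods is due to Kielak and
Linton \cite{KL} and to Fisher \cite{F1}. They assume cohomological dimension
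two, which is not available here.

\section{Novikov Rings}

We fix a prime $p$ and put $k=\mathbb F_p$. Modules are left modules, and
$I_N$ is the augmentation ideal of $kN$. For a finitely generated group $N$ and
a finite $kN$-module $V$ let
$$
z(V)=z_N(V)=\dim Z^1(N,V)=\dim\Hom_N(I_N,V)
$$
be the dimension of the space of derivations. This function is subadditive on
short exact sequences. We have $z(V)-\dim V=\dim H^1(N,V)-\dim H^0(N,V)$. So if
$N'$ has index $n$ in $N$ and $V$ is a finite $kN'$-module, Shapiro's lemma
gives
\begin{equation}\label{shapiro}
z_{N'}(V)-\dim V=z_N(\Ind_{N'}^NV)-n\dim V .
\end{equation}

Let $\phi\colon N\to\Z$ be an epimorphism. We call $\phi(g)$ the {\em level} of
$g$. The {\em Novikov ring} $\Lambda^+=\Lambda^+(N,\phi)$ consists of the formal
sums $\sum a_gg$, with $a_g\in k$, that have only finitely many terms below any
given level. We put $\Lambda^-=\Lambda^+(N,-\phi)$.

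In the rest of this section $F$ is a free pro-$p$ group of finite positive rank
and $N$ is a finitely generated dense subgroup. Let $F_i$ be the $i$-th term of
the Frattini series of $F$ and put $N_i=N\cap F_i$. As $F_i^{\rm ab}$ is torsion
free, $N_i\to N_i/N_{i+1}$ factors through a torsion free abelian group. Thus
$N$ is residually finite rationally solvable (RFRS), with witnessing chain
$(N_i)$. Also, the groups $N/(N\cap\gamma_jF)$ are torsion free nilpotent, and
the subgroups $N\cap\gamma_jF$ have trivial intersection. Therefore $kN$ has a
Hughes-free division ring of fractions $D$ \cite[Corollary~1.3]{J1}.

Let $D_i$ be the division subring generated by $kN_i$ and let $n=(N:N_i)$. A
transversal of $N_i$ in $N$ is a basis of $D$ over $D_i$. So right
multiplication embeds $D$ in $\Mat_n(D_i)$, and $kN$ in $\Mat_n(kN_i)$. We need
two facts about $D$. The first is \cite[Theorem~1.2]{J1}. The second is Kielak's
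description of $D$ \cite{Ki}, extended to all fields in \cite[Appendix]{J1};
see also \cite[Section~5]{F2}.

\begin{theorem}\label{division ring}
\leavevmode
\begin{enumerate}
\item
The rank over $D$ of a matrix over $kN$ is the limit of its ranks over the Ore
division rings of fractions of the rings $k[N/(N\cap\gamma_jF)]$.
\item
For every finite subset $X$ of $D$ there are an index $i$, an epimorphism
$\phi\colon N_i\to\Z$, and a ring $kN_i\subseteq\mathcal R\subseteq D_i$, such
that $X\subseteq\Mat_n(\mathcal R)$ and both inclusions
$kN_i\to\Lambda^\pm(N_i,\phi)$ extend to homomorphisms on $\mathcal R$.
\end{enumerate}
\end{theorem}

\begin{prop}\label{novikov}
Let $L$ be a finitely generated $kN$-module such that
$\dim\Hom_N(L,V)=\rho\dim V$ for every finite $k[[F]]$-module $V$. Then:
\begin{enumerate}
\item
There are an index $i$ and an epimorphism $\phi\colon N_i\to\Z$ such that both
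modules $\Lambda^\pm(N_i,\phi)\otimes_{kN_i}L$ are free of rank
$\rho\,(N:N_i)$.
\item
$\dim\Hom_N(L,V)\ge\rho\dim V$ for every finite $kN$-module $V$.
\end{enumerate}
\end{prop}

\begin{proof}
We use the duality between $\Hom_N(L,V)$ and $V^*\otimes_{kN}L$.

(a)
By Nakayama's lemma there is an epimorphism
$k[[F]]^\rho\to k[[F]]\otimes_{kN}L$. For every finite quotient $G$ of $F$ it
becomes an isomorphism over $k[G]$, by a count of dimensions. Hence it is an
isomorphism.

Write $L=(kN)^m/Y$. The ring $k[[F/\gamma_jF]]$ is a noetherian domain, and its
division ring of fractions contains that of $k[N/(N\cap\gamma_jF)]$. So over the
latter every finite subset of $Y$ has rank at most $m-\rho$. Choose $m-\rho$
elements of $Y$ with independent images in $k^m$, and let $M$ be the matrix with
these rows. A square submatrix of size $m-\rho$ is invertible over the local
ring $k[[F]]$. By Theorem~\ref{division ring}(a), the rows of $M$ form a basis
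of the $D$-span of $Y$.

Choose $B\in\GL_m(D)$ with $MB=(\,1\ \ 0\,)$. Then the last $\rho$ coordinates
of $yB$ vanish for every $y\in Y$. Apply Theorem~\ref{division ring}(b) to the
entries of $B$ and $B^{-1}$. As a $kN_i$-module, $L=(kN_i)^{mn}/Y$. The matrix
$B$ becomes an element of $\GL_{mn}(\mathcal R)$ that maps the $\mathcal R$-span
of $Y$ onto the span of the first $(m-\rho)n$ basis vectors. Thus
$\mathcal R\otimes_{kN_i}L\cong\mathcal R^{\rho n}$, and (a) follows.

(b)
Let $g\in N_i$ act on $V^*[\tau^{\pm1}]$ from the right as $g\tau^{\phi(g)}$.
This extends to an action of $\Lambda^+$ on $V^*((\tau))$. So by (a) the
finitely generated $k[\tau^{\pm1}]$-module $V^*[\tau^{\pm1}]\otimes_{kN_i}L$ has
rank $\rho n\dim V$. Putting $\tau=1$ we get
$$
\rho n\dim V\le\dim\Hom_{N_i}(L,V)=\dim\Hom_N(L,k[N/N_i]\otimes V).
$$
As $N/N_i$ is a $p$-group, $k[N/N_i]\otimes V$ has a filtration with $n$ factors
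isomorphic to $V$. So the right hand side is at most $n\dim\Hom_N(L,V)$.
\end{proof}

\section{Finite Modules over HNN Extensions}

In this section $H$ is a free group with a finite basis $\Sigma$, and
$\psi\colon A\to B$ is an isomorphism between free factors of $H$ such that
$A\cap gBg^{-1}=1$ for all $g\in H$. We put
$$
N=\langle H,t\mid tat^{-1}=\psi(a),\ a\in A\rangle .
$$
Recall that submodules of free $kH$-modules are free. Hence a finitely generated
submodule of a finitely presented $kH$-module is finitely presented.

The first lemma is a linear form of M.~Hall's theorem. It goes back to Lewin
\cite{Le}.

\begin{lemma}\label{hall}
Let $Y$ be a finite subspace of a finitely presented $kH$-module $P$. Then $P$
has a free submodule of finite rank and finite codimension that meets $Y$
trivially.
\end{lemma}

\begin{proof}
Enlarge $Y$ to the span of the translates of the generators of $P$ by all words
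of length at most $n$. For $s\in\Sigma$ put $Y_s=Y\cap s^{-1}Y$. If $n$ exceeds
the lengths of the words in the relations, then $P$ is the cokernel of the map
of free modules
$$
\bigoplus_{s\in\Sigma}kH\otimes Y_s\to kH\otimes Y,
\qquad 1\otimes y\mapsto s\otimes y-1\otimes sy .
$$
Extend each map $s\colon Y_s\to Y$ to a linear automorphism of $Y$. This makes
$Y$ a $kH$-module, and the same formula gives its standard resolution
$0\to\bigoplus_skH\otimes Y\to kH\otimes Y\to Y\to0$. We get a homomorphism
$P\to Y$ that is the identity on $Y$ and has kernel
$\bigoplus_skH\otimes(Y/Y_s)$.
\end{proof}

The proof of the next lemma uses a combination of subgroups in the manner of
\cite{Gi}.

\begin{lemma}\label{gluing}
Let $P$ be a finitely presented $kH$-module. For $C=A,B$ let $P_C$ be a finitely
generated $kC$-submodule of $P$. Let $\lambda\colon P_A\to P_B$ be a linear
bijection with $\lambda(ax)=\psi(a)\lambda(x)$, and let $0\ne e\in P_B$. Then
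there are a finite $kN$-module $V$ and a $kH$-homomorphism $\theta\colon P\to V$
such that $\theta(e)\ne0$ and $\theta(\lambda x)=t\theta(x)$ for all $x\in P_A$.
\end{lemma}

\begin{proof}
By Lemma~\ref{hall} there is a free submodule $P_0$ of finite codimension with
$e\notin P_0$. Write $P_0=k[X]$, where $X$ is a finite disjoint union of copies
of $H$. The $kC$-module $P_C\cap P_0$ has finite codimension in $P_C$, so it is
finitely generated. Hence it lies in $k[X_C]$, where $X_C\subseteq X$ is a
finite union of cosets $O=Cg$. The group $S_O=g^{-1}Cg$ acts on $O$ from the
right. Free factors are malnormal, so our assumption on $A$ and $B$ gives
$S_O\cap S_{O'}=1$ for distinct cosets $O,O'$ in the same copy of $H$.

Consider one copy of $H$. Make it a tree by joining $x$ to $sx$, for
$s\in\Sigma$, and let $T_O$ be the subtree spanned by $O$. Since $T_O/S_O$ is
finite, the intersections $T_O\cap T_{O'}$ are finite. Choose a finite subtree
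$T_0$ that contains $1$ and all these intersections and meets every $T_O$.
Choose $S'_O$ of finite index in $S_O$ such that $T_O\to T_O/S'_O$ is injective
on the $1$-neighbourhood of $T_0\cap T_O$ in $T_O$. Glue each $T_O/S'_O$ to
$T_0$ along the tree $T_0\cap T_O$. The resulting labelled graph is folded. So
it embeds in the coset graph $H/S$ of its fundamental group $S$, and $S$ is the
free product of the $S'_O$.

Let $\bar X$ be the disjoint union of the sets $H/S$, one for each copy, and let
$J$ be the kernel of $k[X]\to k[\bar X]$. Let $J_C$ be the kernel of
$k[X_C]\to\bigoplus_Ok[O/S'_O]$, where $O$ runs through the cosets that make up
$X_C$. These sets $O/S'_O$ embed disjointly in $\bar X$, so $J\cap k[X_C]=J_C$.
Hence $J\cap P_C$ lies in $J_C$ and has finite codimension in $P_C$. The
augmentation ideal of a free product is the direct sum of the modules induced
from the augmentation ideals of the factors. Therefore
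$$
J=\Ind_A^HJ_A\oplus\Ind_B^HJ_B .
$$

Put $Q_A=J\cap\lambda^{-1}(J\cap P_B)$ and $Q_B=\lambda Q_A$. They generate the
submodule $Q=\Ind_A^HQ_A\oplus\Ind_B^HQ_B$ of $J$, and $Q\cap P_C=Q_C$. The
module $P/Q$ is finitely presented. By Lemma~\ref{hall} it has a finite quotient
$\bar P$ in which both finite spaces $P_C/Q_C$ embed. The image of $e$ in
$\bar P$ is nonzero.

As $A$ and $B$ are free factors of the same rank, $\psi$ extends to an
automorphism of $H$. Let $\bar H$ be the quotient of $H$ by a characteristic
subgroup of finite index that acts trivially on $\bar P$. Embed $\bar P$ in a
finite free $k\bar H$-module $V$. Then $\psi$ induces a linear bijection $t_0$
of $V$ with $t_0(hv)=\psi(h)t_0(v)$. Over the group algebra of the image of $A$
in $\bar H$ the module $V$ is free, and hence injective. By the uniqueness of
injective hulls and the Krull--Schmidt theorem, any two $A$-embeddings of
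$P_A/Q_A$ in $V$ differ by an $A$-automorphism of $V$. So $t_0^{-1}\lambda$
extends to an $A$-automorphism $\beta$ of $V$. Let $t$ act on $V$ as $t_0\beta$,
and let $\theta$ be the map $P\to\bar P\to V$.
\end{proof}

Let $M=H^2(N,kN)$. We view it as a left module, namely, as the second cohomology
with compact supports of the Cayley complex of $N$.

\begin{lemma}\label{coherent}
Every finitely generated $kH$-submodule of $M$ is finitely presented.
\end{lemma}

\begin{proof}
Call a module over a free group {\em tame} if it is a directed union of finitely
presented submodules. We have to show that $M$ is tame over $H$. Tameness is
preserved by direct sums, by induction, and by division by a finitely generated
submodule.

The HNN extension is acylindrical, so $N$ is hyperbolic and $H$ is quasiconvex
\cite{BF,Ka}. As $N$ is torsion free, it is a free product of a free group and
of one-ended hyperbolic groups $G$. Then $M$ is the direct sum of the modules
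induced from the $H^2(G,kG)$. Intersections of quasiconvex subgroups are
quasiconvex. So by Mackey's formula it suffices to show that $H^2(G,kG)$ is tame
over every quasiconvex free subgroup $S$ of such a group $G$.

By \cite{BM}, $H^2(G,kG)$ is the \v Cech cohomology $H^1(\partial G,k)$. By
\cite{BM,Sw}, $\partial G$ is locally connected. The group $S$ acts freely,
properly and cocompactly on $\Omega=\partial G\smallsetminus\partial S$
\cite{Swe}. As $\partial S$ is totally disconnected, we have an exact sequence
$$
H^0(\partial S,k)\to H^1_c(\Omega,k)\to H^1(\partial G,k)\to0 .
$$
The first term is spanned by the characteristic functions of the boundaries of
half-trees, so it is finitely generated over $kS$.

It remains to show that $H^1_c(\Omega,k)$ is tame. Cover $\Omega$ by the
$S$-translates of finitely many connected, relatively compact open sets. The
finitely supported cochains on the nerve form a complex of finitely generated
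free $kS$-modules. Its first cohomology is therefore finitely presented. Since
$\Omega$ is locally connected, these covers can be taken arbitrarily fine on any
compact set. So $H^1_c(\Omega,k)$ is the direct limit of these modules. The maps
to the limit are injective. Indeed, a $1$-cocycle that dies there is the
coboundary of a family of locally constant functions on the members of the
cover, almost all zero, and these functions are constant.
\end{proof}

\begin{prop}\label{hnn}
If $H^2(N,V)=0$ for every finite $kN$-module $V$, then $N$ is free.
\end{prop}

\begin{proof}
Use the generators $\Sigma\cup\{t\}$ and the relators $tat^{-1}\psi(a)^{-1}$,
where $a$ runs through a basis of $A$. This presentation is aspherical, so it
gives an exact sequence
\begin{equation}\label{resolution}
0\to(kN)^c\to(kN)^d\to I_N\to0 .
\end{equation}
If $M=0$, then \eqref{resolution} splits and $I_N$ is projective. As $N$ is
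torsion free, it is then free by Dunwoody's theorem \cite[IV.3.13]{DD}.

Suppose that $M\ne0$. It is generated by the classes $e_a$ dual to the $2$-cells
based at $1$. Defining relations are given by the coboundaries of the edges that
start at $1$. A $2$-cell containing such an edge is based at a point of
$H\cup Ht^{-1}$. So these are $kH$-linear relations among the $e_a$ and the
$t^{-1}e_a$.

Let $P$ be the $kH$-module generated by the $e_a$ and the $t^{-1}e_a$. It is
finitely presented by Lemma~\ref{coherent}. Apply Lemma~\ref{gluing} with
$P_B=\sum_akBe_a$, with $P_A=t^{-1}P_B$, and with $\lambda=t$. The elements
$\theta(e_a)$ satisfy the defining relations, so there is a nonzero
$N$-homomorphism $M\to V$. But $\Hom_N(M,V)$ is dual to $H^2(N,V^*)$, which is
zero. This is a contradiction.
\end{proof}

\section{A Criterion for Freeness}

We consider finitely generated groups $N$ for which there is a number $r$ such
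that
\begin{equation}\label{schreier}
z_N(V)=r\dim V\quad\text{for every finite $kN$-module $V$.}
\end{equation}
By \eqref{shapiro}, this condition passes to subgroups of finite index, with
another $r$.

Let $\phi\colon N\to\Z$ be an epimorphism with kernel $K$, and let $G$ be a
finite quotient of $N$. Map $kN$ to $k[G][\tau^{\pm1}]$ by
$g\mapsto\bar g\tau^{\phi(g)}$, and put
$$
L_G=k[G][\tau^{\pm1}]\otimes_{kN}I_N .
$$
Let $K_G$ be the kernel of $K\to G$. Then $h\mapsto[h]=1\otimes(h-1)$ is a
homomorphism $K_G\to L_G$.

\begin{lemma}\label{alexander}
Assume that $N$ is residually $p$ and satisfies \eqref{schreier}. Let $S\le K$.
\begin{enumerate}
\item
$L_G$ is a free $k[\tau^{\pm1}]$-module of rank $r|G|$.
\item
If $[h]$ is a torsion element of this module for every $G$ and every
$h\in S\cap K_G$, then $S=1$.
\item
If $S$ is finitely generated and is normalized by an element of
$N\smallsetminus K$, then $S=1$.
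\end{enumerate}
\end{lemma}

\begin{proof}
(a)
The module is finitely generated. By \eqref{schreier}, its fibre at each maximal
ideal has dimension $r|G|$ over the residue field.

(b)
Let $G=N/N'$. By (a), $[h]=0$. The map $h\mapsto1\otimes(h-1)$ embeds
$N'/[N',N']N'^p=H_1(N,k[G])$ in $k[G]\otimes_{kN}I_N$. So $S\le N'$ implies
$S\le[N',N']N'^p$. Starting with $N'=N$ and iterating, we see that $S$ dies in
every finite $p$-quotient of $N$.

(c)
Given $G$, choose a nonzero power $u$ of the normalizing element that dies in
$G$. Then $[uhu^{-1}]=\tau^{\phi(u)}[h]$. So the image of $S\cap K_G$ in $L_G$
is a finite group invariant under $\tau^{\phi(u)}$. Now apply (b).
\end{proof}

\begin{theorem}\label{criterion}
Let $N$ be a finitely generated dense subgroup of a free pro-$p$ group. If $N$
satisfies \eqref{schreier}, then $N$ is free.
\end{theorem}

\begin{proof}
We may assume that $N\ne1$. As $N$ is torsion free, Stallings' theorem allows us
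to replace it by any subgroup of finite index.

\Part{A}{Two derivations.}
Apply Proposition~\ref{novikov}(a) to $L=I_N$. The $kN_i$-module $I_{N_i}$ is a
direct summand of $I_N$. So after replacing $N$ by $N_i$ we have an epimorphism
$\phi\colon N\to\Z$ such that both modules $\Lambda^\pm\otimes_{kN}I_N$ are
projective. Let $K=\ker\phi$. Generate $N$ by an element $t$ of level $1$ and a
finite subset $\Sigma_0$ of $K$.

Let $C$ be the free $kN$-module of $1$-chains on the Cayley graph, with boundary
map $\partial\colon C\to I_N$. The level of an edge is that of its initial
vertex. Put $C^\pm=\Lambda^\pm\otimes_{kN}C$, and choose sections $\sigma^\pm$
of the maps $C^\pm\to\Lambda^\pm\otimes_{kN}I_N$. Then
$$
c^\pm(g)=\sigma^\pm(1\otimes(g-1))
$$
defines derivations $c^\pm\colon N\to C^\pm$. The kernels of the two maps are
direct summands, and they are generated by $\ker\partial$. So there are
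$y_1,\dots,y_m\in\ker\partial$ that generate both kernels. Choose $b$ such that
all $y_j$ are supported in the levels $[-b,b]$.

\Part{B}{$K$ is locally free.}
Otherwise, by Grushko's theorem, $K$ has a finitely generated subgroup $S$ that
is freely indecomposable and not cyclic. By Stallings' theorem, $H^1(S,kS)=0$.
Now $C^+$ is an ascending union of direct products of free $kS$-modules, and $S$
is finitely generated. So $c^+$ is inner on $S$. Hence there is
$u\in\Lambda^+\otimes_{kN}I_N$ with $1\otimes(h-1)=(h-1)u$ for all $h\in S$.
Extend scalars along $\Lambda^+\to k[G]((\tau))$. For $h\in S\cap K_G$ the right
hand side vanishes, so $[h]$ is a torsion element of $L_G$. By
Lemma~\ref{alexander}(b), $S=1$, a contradiction.

\Part{C}{$K$ is free.}
For $n\ge0$ let $J_n$ be the set of $g\in K$ such that $c^+(g)$ is supported in
levels $\ge-n$ and $c^-(g)$ is supported in levels $\le n$. These sets increase
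and their union is $K$.

The part of $c^+(g)$ below level $-n$ and the part of $c^-(g)$ above level $n$
are finite sums. Together they define a derivation $\delta$ from $K$ to the free
$kK$-module $C\oplus C$, and $J_n=\ker\delta$. By \cite[IV.2.8--2.9]{DD}, $K$
acts on a tree with finite, hence trivial, edge stabilizers, such that a
subgroup fixes a vertex if and only if $\delta$ is inner on it. A nontrivial
subgroup of $K$ fixes no nonzero element of a free module. So $J_n$ is trivial
or is the full stabilizer of a vertex. In either case it is a free factor
of~$K$.

Let $g\in J_n$ and choose $y\in C$ with $\partial y=g-1$. Write
$y-c^+(g)=\sum\mu_jy_j$ with $\mu_j\in\Lambda^+$. Let $\mu'_j\in kN$ be the part
of $\mu_j$ below level $-n$. Then
$$
y'=y-\sum\mu'_jy_j=c^+(g)+\sum(\mu_j-\mu'_j)y_j
$$
is a finite chain supported in levels $\ge-n-b$. Next write
$y'-c^-(g)=\sum\nu_jy_j$ with $\nu_j\in\Lambda^-$, and let $\nu'_j$ be the part
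of $\nu_j$ above level $n$. Then $y'-\sum\nu'_jy_j$ is supported in the levels
$[-n-b,n+b]$ and has boundary $g-1$. So $1$ and $g$ are joined by a path whose
edges lie in these levels. Hence $J_n$ lies in the group generated by the
$t^j\Sigma_0t^{-j}$ with $|j|\le n+b$. It is a retract of that group, so it is
finitely generated, and it is free by Part~B. As each $J_n$ is a free factor of
$J_{n+1}$, the union $K$ is free.

\Part{D}{An HNN decomposition.}
Let $\psi$ be conjugation by $t$. Linton \cite{Li} proves that if $K$ is free
and $K\rtimes_\psi\Z$ is finitely generated, then $K$ is the free product of a
finitely generated group $E$ and of finitely generated groups $C_j=\psi^j(C_0)$,
$j\in\Z$. Choose $q$ so that $A_0=E*C_{-q}*\dots*C_q$ contains $\psi(E)$ and
$\psi^{-1}(E)$, and put $A_j=\psi^j(A_0)$. By induction on $n\ge1$,
$$
H_n:=\langle A_0,\dots,A_n\rangle
=A_0*C_{q+1}*\dots*C_{q+n}=C_{-q}*\dots*C_{-q+n-1}*A_n .
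$$
So $K$ is the amalgam, along a line, of the groups $\psi^{jn}(H_n)$ over the
groups $A_{jn}$. In other words, $\langle K,t^n\rangle$ is the HNN extension of
$H_n$ that identifies the free factors $A_0$ and $A_n$.

Let $\mathcal E_n$ be the set of nontrivial elements of $K$ that are conjugate
in $K$ both into $A_0$ and into $A_n$. We claim that $\mathcal E_n$ is empty for
large $n$. The action on the tree of the amalgam with $n=1$ shows that an
element of $\mathcal E_{n+1}$ is conjugate into each of $A_0,\dots,A_{n+1}$. So
$\mathcal E_{n+1}\subseteq\mathcal E_n\cap\psi(\mathcal E_n)$.

By the Kurosh theorem, $\mathcal E_n$ consists of the nontrivial elements
conjugate into a member of a {\em free factor system}. This is a finite family
of nontrivial finitely generated subgroups $S_j$ whose free product is a free
factor of $K$. Its complexity is $\sum(2\rank S_j-1)$. If the set of elements of
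one system is contained in that of another, then each member of the first is
conjugate into a member of the second. The first system then has smaller
complexity, unless the two agree up to conjugacy.

Hence $\mathcal E_n=\mathcal E_{n+1}\subseteq\psi(\mathcal E_n)$ for large $n$.
As $\psi$ preserves complexity, it permutes the conjugacy classes of the $S_j$.
So each $S_j$ is normalized by an element outside $K$. By
Lemma~\ref{alexander}(c) the system is empty, as claimed.

\Part{E}{Conclusion.}
Replace $N$ by $\langle K,t^n\rangle$ with $n$ large, and $\phi$ by $\phi/n$.
Then $N$ is as in Section~3. Tensor \eqref{resolution} with
$k[N/K]=k[\tau^{\pm1}]$. It stays exact, because $H_2(K,k)=0$. So $d-c=r$, by
Lemma~\ref{alexander}(a) with $G=1$. For every finite module $V$ the exact
sequence
$$
0\to Z^1(N,V)\to V^d\to V^c\to H^2(N,V)\to0
$$
and \eqref{schreier} now give $H^2(N,V)=0$. By Proposition~\ref{hnn}, $N$ is
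free.
\end{proof}

\section{Neutral Quotients}

In this section $N$ is an arbitrary finitely generated group, $z=z_N$, and $V,W$
denote finite $kN$-modules. Tensor products over $k$ carry the diagonal action.

\begin{definition}
We call $V$ {\em neutral} if $z(V\otimes W)=\dim V\cdot z(W)$ for every $W$. A
finite quotient $G$ of $N$ is {\em neutral} if $k[G]$ is. We denote by $R(N)$
the intersection of the kernels of all neutral quotients that are $p$-groups.
\end{definition}

Thus $R(N)$ is a characteristic subgroup. By \eqref{shapiro}, $G=N/N'$ is
neutral if and only if Schreier's formula
\begin{equation}\label{index formula}
z_{N'}(W)-\dim W=|G|\,\bigl(z_N(W)-\dim W\bigr)
\end{equation}
holds for every $W$. Direct sums and tensor products of neutral modules are
neutral.

\begin{lemma}\label{neutral}
\leavevmode
\begin{enumerate}
\item
If $G$ is a neutral quotient, then every finite $kG$-module is neutral.
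\item
If $V$ is neutral, then so is the image $G$ of $N$ in $\GL(V)$.
\item
If $G$ is a finite quotient and $z(k[G]\otimes W)\ge|G|z(W)$ for every $W$, then
$G$ is neutral.
\end{enumerate}
\end{lemma}

\begin{proof}
(a)
If $V$ is a $kG$-module, then $k[G]\otimes V\cong k[G]^{\dim V}$. So
$$
|G|z(V\otimes W)=z(k[G]\otimes V\otimes W)=\dim V\cdot|G|z(W).
$$

(b)
Choose $v\in V^{\dim V}$ with trivial stabilizer in $G$. The vectors $(1,gv)$
are pairwise non-proportional, so their $|G|$-th tensor powers are linearly
independent. Hence the neutral module $U=(k\oplus V^{\dim V})^{\otimes|G|}$
contains the injective module $k[G]$, say $U=k[G]\oplus U'$ (compare
\cite{BK}). Then $U^{\otimes m}$ is the direct sum of $U'^{\otimes m}$ and a
free $kG$-module. The function $z$ is bounded by a constant times the dimension,
and $\dim U'<\dim U$. So
$$
z(W)=\lim_{m\to\infty}\frac{z(U^{\otimes m}\otimes W)}{(\dim U)^m}
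=\frac{z(k[G]\otimes W)}{|G|}.
$$

(c)
The function $f(W)=z(k[G]\otimes W)-|G|z(W)$ is nonnegative and additive on
direct sums. Let $S$ be a Sylow $p$-subgroup of $G$ and put
$W'=k[G/S]\otimes W$. The module $k[G]$ has a filtration with $|S|$ factors
isomorphic to $k[G/S]$. Therefore
$$
z(k[G]\otimes W')=(G:S)\,z(k[G]\otimes W)\le|G|z(W').
$$
So $f(W')=0$. As $W$ is a direct summand of $W'$, also $f(W)=0$.
\end{proof}

By (a) and (b), the neutral quotients are exactly the finite quotients of a
profinite quotient $\Pi$ of $\hN$, and the neutral modules are exactly the
finite $k[[\Pi]]$-modules.

\begin{lemma}\label{norms}
There is $r$ such that $\dim Z^1(\Pi,V)=r\dim V$ for every neutral $V$.
\end{lemma}

\begin{proof}
Consider the image of the map $Z^1(N,V\otimes k[G])\to Z^1(N,V)$ induced by the
augmentation. It decreases as the finite quotient $G$ grows. Let $E(V)$ be its
eventual value. Then $E$ is a subfunctor of $Z^1(N,-)$ that contains the inner
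derivations. If $V\to V''$ is onto, then $V\otimes k[G]\to V''\otimes k[G]$
splits for large $G$, so $E(V)\to E(V'')$ is onto.

Put $r=\dim E(k)$. If $V$ is neutral and $G$ is large, then
$$
\dim E(V)=z(V\otimes k[G])-z(V\otimes I_G)
=\dim V\cdot\bigl(z(k[G])-z(I_G)\bigr)=r\dim V .
$$
In particular, $E$ is exact on neutral modules. It remains to show that
$E(V)=Z^1(\Pi,V)$ for neutral $V$. A derivation $\alpha\colon N\to V$ defines an
extension $0\to V\to V_\alpha\to k\to0$, and $\alpha\in Z^1(\Pi,V)$ if and only
if $V_\alpha$ is neutral.

Suppose that $V_\alpha$ is neutral. As $\alpha$ is inner in $V_\alpha$, it lies
in the kernel of $E(V_\alpha)\to E(k)$. By exactness, $\alpha\in E(V)$.

Conversely, let $\alpha\in E(V)$ and $\beta\in Z^1(N,W)$. Choose a normal
subgroup $N'$ of finite index on which $\beta$ vanishes. By the definition of
$E$ and Shapiro's lemma, the class of $\alpha$ is the corestriction of some
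$\alpha'\in H^1(N',V)$. Hence
$\alpha\cup\beta=\operatorname{cor}(\alpha'\cup\operatorname{res}\beta)=0$ in
$H^2(N,V\otimes W)$. This product is the obstruction to lifting $\beta$ to
$V_\alpha\otimes W$. So $z(V_\alpha\otimes W)=z(V\otimes W)+z(W)$, and
$V_\alpha$ is neutral.
\end{proof}

The next theorem is the central step of the paper.

\begin{theorem}\label{free quotient}
For every finitely generated group $N$, the group $N/R(N)$ is free, and all its
finite quotients are neutral quotients of $N$.
\end{theorem}

\begin{proof}
Let $F$ be the maximal pro-$p$ quotient of $\Pi$. Then $\bar N=N/R(N)$ is a
dense subgroup of $F$, and we may assume that $F\ne1$. For finite
$k[[F]]$-modules $V$ we have $Z^1(F,V)=Z^1(\Pi,V)$. By Lemma~\ref{norms} this
functor is exact. So $F$ has cohomological dimension at most $1$, and hence is a
free pro-$p$ group.

Fix $W$ and put $L=k\bar N\otimes_{kN}(I_N\otimes W^*)$. This is a finitely
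generated $k\bar N$-module, and $\Hom_{\bar N}(L,V)=Z^1(N,V\otimes W)$ for every
finite $k\bar N$-module $V$. Finite $k[[F]]$-modules are neutral, so
Proposition~\ref{novikov} applies with $\rho=z(W)$. It gives
$z(V\otimes W)\ge\dim V\cdot z(W)$ for every finite $k\bar N$-module $V$. By
Lemma~\ref{neutral}(c), every finite quotient of $\bar N$ is neutral.

Let $V$ be a finite $k\bar N$-module. Every derivation $\bar N\to V$ factors
through a finite quotient of $\bar N$, and so through $\Pi$. Hence
$z_{\bar N}(V)\le r\dim V$. If $V$ is a $k[[F]]$-module then equality holds,
since $Z^1(F,V)\subseteq Z^1(\bar N,V)$. By Proposition~\ref{novikov}(b), applied
to $I_{\bar N}$, equality holds for all $V$. So $\bar N$ is free by
Theorem~\ref{criterion}.
\end{proof}

\section{Profinite Trees}

A {\em profinite tree} $T$ consists of profinite spaces $V(T)$ and $E(T)$ and
two continuous incidence maps $E(T)\to V(T)$, such that the sequence
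\begin{equation}\label{tree}
0\to\widehat\Z[[E(T)]]\to\widehat\Z[[V(T)]]\to\widehat\Z\to0
\end{equation}
is exact. Let $F$ be a free group of finite rank. A free profinite product
$G_1\amalg\dots\amalg G_n\amalg\widehat F$ acts on its standard tree with trivial
edge stabilizers, and each nontrivial vertex stabilizer is a conjugate of some
$G_i$ \cite[Chapter~6]{Ri}.

Let a profinite group act on a profinite tree $T$ with trivial edge stabilizers.
We use the following facts from \cite[Section~4.1]{Ri}.
\begin{itemize}
\item
A finite subgroup fixes a vertex, and a nontrivial subgroup fixes at most one
vertex.
\item
The quotient of $T$ by a closed subgroup generated by its vertex stabilizers is
a profinite tree.
\item
If the action is free, then the group is projective.
\end{itemize}
Recall also that open subgroups of projective groups have torsion free
abelianization.

In the next two lemmas $N$ is finitely generated and $\hN$ acts on $T$ with
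trivial edge stabilizers. Let $\widetilde N$ be the closed subgroup generated by
the vertex stabilizers. Then $\hN/\widetilde N$ acts freely on
$\widetilde N\backslash T$, so it is projective.

\begin{lemma}\label{tree neutral}
Every finite quotient $G$ of $\hN/\widetilde N$ is a neutral quotient of $N$.
\end{lemma}

\begin{proof}
For a finite $\Z N$-module $W$ of any order put
$$
f(W)=\log|Z^1(N,\Z[G]\otimes W)|-|G|\log|Z^1(N,W)| .
$$
We first show that $f$ is additive on short exact sequences. The vertex
stabilizers die in $G$, so there is a continuous equivariant map $V(T)\to G$.
Hence the $\hN$-space $V(T)\times G$ is a disjoint union of $|G|$ copies of
$V(T)$. The first term of \eqref{tree} is a free module, so
$H^2(\hN,W)=\Ext^2(\widehat\Z[[V(T)]],W)$. We obtain an isomorphism, natural
in~$W$,
$$
H^2(\hN,\Z[G]\otimes W)=\Ext^2(\widehat\Z[[V(T)\times G]],W)
\cong H^2(\hN,W)^{|G|}.
$$
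If $0\to W'\to W\to W''\to0$ is exact, the cokernel of $Z^1(N,W)\to Z^1(N,W'')$
is the kernel of $H^2(\hN,W')\to H^2(\hN,W)$. Additivity follows.

Let $G_1=N/N_1$ be a finite quotient through which $N\to G$ factors, and write
$g\mapsto\bar g$ for the map $G_1\to G$. Let $J$ be the tensor product of
$\Z[G_1]$ with the augmentation ideal of $\Z N$, taken over $\Z N$. Let $\zeta$
be the character of $\mathbb Q\otimes J$. For $g\ne1$, the number $\zeta(g)+1$
is the trace of $g$ on $H_1(N_1,\mathbb Q)$.

Let $\ell$ be a prime and $Y$ a $\Z_\ell[G_1]$-lattice with character $\chi$.
The group $Z^1(N,Y/\ell^nY)=\Hom_{G_1}(J,Y/\ell^nY)$ is the kernel modulo
$\ell^n$ of a fixed matrix. So its order is
$\ell^{\,n\langle\zeta,\chi\rangle+O(1)}$. The same applies to $\Z[G]\otimes Y$.
As $f(Y/\ell^nY)=nf(Y/\ell Y)$, we get
\begin{equation}\label{character}
f(Y/\ell Y)=-\frac{|G|\log\ell}{|G_1|}\sum_{\bar g\ne1}\zeta(g)\chi(g).
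\end{equation}

We claim that $\zeta(g)=0$ whenever $\bar g\ne1$. For this we may replace $N$ by
the preimage of $\langle g\rangle$, keeping $N_1$, and $G$ by a quotient of
$\langle\bar g\rangle$ of prime order $\ell$. If $\ell W=0$, then
$\Z[G]\otimes W$ has a filtration with $\ell$ factors isomorphic to $W$. So
$\ell f(W)=f(\Z[G]\otimes W)$, and this is $0$ because
$\Z[G]\otimes\Z[G]\cong\Z[G]^\ell$. Now \eqref{character} with $\chi=\zeta$
gives $\sum_{\bar g\ne1}\zeta(g)^2=0$. As $\zeta$ is rational valued, the claim
follows.

Return to the original $N$ and $G$. By \eqref{character} with $\ell=p$, the
function $f$ vanishes on the reductions of all $\Z_p[G_1]$-lattices, and so on
all projective $kG_1$-modules. These span a subgroup of finite index in the
Grothendieck group of finite $kG_1$-modules. Hence $f$ vanishes on all of them,
and $G_1$ can be taken arbitrarily large.
\end{proof}

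\begin{lemma}\label{factor}
The image of $R(N)$ in $\hN/\widetilde N$ is trivial.
\end{lemma}

\begin{proof}
Put $P=\hN/\widetilde N$. Let $U$ be an open normal subgroup of $P$ and $N'$ its
preimage in $N$. It suffices to show that $R(N)$ dies in
$P/\overline{[U,U]}$.

We first show that $R(N')$ dies in $U^{\rm ab}$. The image $\Delta$ of $N'$ in
$U^{\rm ab}$ is free abelian of finite rank. Let $W$ be a finite $kN'$-module,
let $\rho=z_{N'}(W)$, and put $L=k\Delta\otimes_{kN'}(I_{N'}\otimes W^*)$. Let
$A$ be a finite quotient of $U^{\rm ab}$. It is a neutral quotient of $N'$, by
Lemma~\ref{tree neutral}. So $\dim\Hom_\Delta(L,V)=\rho\dim V$ for every finite
$kA$-module $V$. Taking $V$ simple, and then $V=kA$, we see that
$kA\otimes_{k\Delta}L$ is free of rank $\rho$. Thus the Fitting ideal
$\Fitt_{\rho-1}(L)$ dies in every $kA$. As $k\Delta$ embeds in $\prod_AkA$, this
ideal is zero.

Now let $B=\Delta/p^n\Delta$. Over the local ring $kB$ the module
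$kB\otimes_{k\Delta}L$ has $\rho$ generators, and its ideal $\Fitt_{\rho-1}$ is
zero. So it is free of rank $\rho$. This holds for every $W$, so $B$ is a neutral
quotient of $N'$. As $n$ is arbitrary, $R(N')$ dies in $\Delta$.

Thus $N/R(N')$ maps to $P/\overline{[U,U]}$. The latter group is torsion free.
Indeed, $U^{\rm ab}$ is torsion free, and an element $x\notin U$ has nontrivial
image in the torsion free group $(\langle x\rangle U)^{\rm ab}$. So the map
factors through the quotient $E$ of $N/R(N')$ by the subgroup generated by the
elements of finite order.

By Theorem~\ref{free quotient}, $N/R(N')$ is virtually free. So it is the
fundamental group of a finite graph of finite groups, and $E$ is free. All
finite quotients of $N'/R(N')$ are neutral for $N'$, by the same theorem, and
$N/N'$ is neutral for $N$, by Lemma~\ref{tree neutral}. Applying
\eqref{index formula} twice, and then Lemma~\ref{neutral}(a), we see that all
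finite quotients of $N/R(N')$ are neutral for $N$. As $E$ is residually $p$, the
group $R(N)$ dies in $E$.
\end{proof}

Our last tool is the shortening argument of Rips and Sela \cite{RS}, in the form
for free products due to Jaligot and Sela \cite{JS}; see also
\cite[Section~5]{GHu}.

\begin{theorem}\label{shortening}
Let $\Gamma$ be finitely generated, freely indecomposable, and not infinite
cyclic. Let $h_i\colon\Gamma\to A_i*B_i$ be a sequence of homomorphisms, none of
whose images is conjugate into a factor. Then there are
$\alpha_i\in\Aut(\Gamma)$ and $1\ne g\in\Gamma$ such that $h_i(\alpha_i(g))=1$
for infinitely many $i$.
\end{theorem}

\begin{proof}
By \cite[Proposition~16]{JS}, if a limit group over free products is not
entirely elliptic and admits no free splitting relative to its elliptic
elements, then each of its shortening quotients is a proper quotient. Choose
$\alpha_i$ so that $h_i\alpha_i$ is shortest, in terms of the displacement of a
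fixed generating set in the Bass--Serre tree. Suppose that there is no $g$ as
required. Then a subsequence of the $h_i\alpha_i$ converges to $\Gamma$ itself,
as a limit group over free products. It is not entirely elliptic, since
otherwise almost all the images would fix a vertex, by Serre's lemma. The terms
of the sequence cannot be shortened, so this limit group is its own shortening
quotient. This is a contradiction.
\end{proof}

\begin{theorem}\label{main}
Let $\Gamma$ be a finitely generated residually finite group. Suppose that $\hG$
acts on a profinite tree $T$ with trivial edge stabilizers and fixes no vertex.
Then $\Gamma$ is infinite cyclic or a nontrivial free product.
\end{theorem}

\begin{proof}
Let $N_i$ be the intersection of the subgroups of $\Gamma$ of index at most $i$.
The group $Q_i=\hG/\widetilde N_i$ acts on the profinite tree
$T_i=\widetilde N_i\backslash T$ with trivial edge stabilizers. We have
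$T=\varprojlim T_i$. By compactness, $\Gamma$ fixes no vertex of $T_i$ if $i$ is
large. We consider only such $i$.

By Theorem~\ref{free quotient}, $\Gamma_i=\Gamma/R(N_i)$ is an extension of a
free group by $\Gamma/N_i$. So it acts, without inversions, on a simplicial tree
$X$ with finite stabilizers. By Lemma~\ref{factor}, the map $\Gamma\to Q_i$
factors through $\Gamma_i$. A finite subgroup of $\Gamma_i$ embeds in
$\Gamma/N_i$, and hence in $Q_i$. So every nontrivial finite subgroup of
$\Gamma_i$ fixes exactly one vertex of $T_i$.

Let $X'$ be obtained from $X$ by collapsing all edges with nontrivial
stabilizer. We claim that $\Gamma_i$ fixes no vertex of $X'$. Otherwise it
preserves a subtree $Y$ of $X$ all of whose edges have nontrivial stabilizers.
The group $\Gamma_i$ is infinite, as it fixes no vertex of $T_i$. So $Y$ is not
a point. Assign to each vertex of $Y$ the unique vertex of $T_i$ fixed by its
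stabilizer. This map is equivariant. It takes the same value at the two ends of
an edge, so it is constant. Its value is fixed by $\Gamma$, a contradiction.

Thus $\Gamma_i$ acts on $X'$ with trivial edge stabilizers and no fixed vertex.
So it is infinite cyclic or a nontrivial free product. In both cases there is a
homomorphism $h_i$ from $\Gamma$ to a free product, with kernel $R(N_i)$, whose
image is not conjugate into a factor. As $R(N_i)$ is characteristic in $\Gamma$,
it is also the kernel of $h_i\alpha$ for every $\alpha\in\Aut(\Gamma)$. A
nontrivial element of $\Gamma$ lies in only finitely many $N_i$, so the
conclusion of Theorem~\ref{shortening} fails. Hence $\Gamma$ is infinite cyclic
or freely decomposable.
\end{proof}

Let $\Gamma$ be finitely generated and residually finite. Its {\em Grushko
decomposition} is $\Gamma=\Gamma_1*\dots*\Gamma_m*F_r$, where $F_r$ is free of
rank $r$ and the $\Gamma_j$ are nontrivial, freely indecomposable, and not
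infinite cyclic. Then
\begin{equation}\label{grushko}
\hG=\hG_1\amalg\dots\amalg\hG_m\amalg\widehat F_r .
\end{equation}
By Theorem~\ref{main}, each $\hG_j$ fixes a vertex whenever $\hG$ acts on a
profinite tree with trivial edge stabilizers.

\begin{corollary}\label{kurosh}
Let $H$ be a closed subgroup of a free profinite product
$G_1\amalg\dots\amalg G_n$. Suppose that $H$ is isomorphic to the profinite
completion of a finitely generated group. Then
$$
H=H_1\amalg\dots\amalg H_m\amalg\widehat F_r,
$$
where each $H_j$ is contained in a conjugate of some $G_i$.
\end{corollary}

\begin{proof}
Write $H=\hG$. Replacing $\Gamma$ by its image in $H$, we may assume that it is
residually finite. Now use \eqref{grushko} and the action of $H$ on the standard
tree.
\end{proof}

A finitely generated residually finite group is {\em profinitely rigid} if it is
isomorphic to every such group with the same completion.

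\begin{corollary}\label{detection}
Let $\Gamma$ and $\Gamma'$ be finitely generated residually finite groups.
\begin{enumerate}
\item
$\Gamma$ is a nontrivial free product if and only if $\hG$ is a nontrivial free
profinite product.
\item
Let $\Gamma=\Gamma_1*\dots*\Gamma_m*F_r$ and
$\Gamma'=\Gamma'_1*\dots*\Gamma'_n*F_s$ be the Grushko decompositions, and let
$\theta\colon\hG\to\hG'$ be an isomorphism. Then $m=n$ and $r=s$, and after
renumbering $\theta(\hG_j)$ is conjugate to $\hG'_j$ for every $j$.
\item
If $\hG\cong\hG'$, then $\Gamma$ and $\Gamma'$ have the same number of ends.
\item
If $\Gamma$ and $\Gamma'$ are profinitely rigid, then so is $\Gamma*\Gamma'$.
\end{enumerate}
\end{corollary}

\begin{proof}
(a)
A nontrivial free profinite product is nonabelian and fixes no vertex of its
standard tree. So one direction is Theorem~\ref{main}. The other holds because
completion commutes with free products.

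(b)
Identify the two completions by $\theta$. Each $\hG_j$ lies in a conjugate of
some $\hG'_l$, and each $\hG'_l$ lies in a conjugate of some $\hG_j$.
Stabilizers of distinct vertices of a standard tree meet trivially. So these
inclusions are equalities, and they match the two families bijectively. Dividing
by the closed normal subgroup that they generate, we get
$\widehat F_r\cong\widehat F_s$.

(c)
Being finite and being virtually infinite cyclic are determined by the
completion. Suppose that $\Gamma$ has infinitely many ends. By Stallings'
theorem it splits over a finite subgroup. A normal subgroup of finite index that
meets this subgroup trivially is a nontrivial free product. By (a), so is the
corresponding subgroup of $\Gamma'$. Hence $\Gamma'$ has more than one end, and
so infinitely many.

(d)
Let $\Delta$ be finitely generated and residually finite, with the same
completion as $\Gamma*\Gamma'$. By (b) we can group its Grushko factors so that
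$\Delta=\Delta_1*\Delta_2$, with $\widehat\Delta_1\cong\hG$ and
$\widehat\Delta_2\cong\hG'$. Then $\Delta_1\cong\Gamma$ and
$\Delta_2\cong\Gamma'$.
\end{proof}

\begin{corollary}\label{projective}
A finitely generated residually finite group with projective profinite
completion is free.
\end{corollary}

\begin{proof}
A finitely generated projective group embeds in a free profinite group of finite
rank, so it acts freely on a profinite tree. Hence $m=0$ in \eqref{grushko}.
\end{proof}

\begin{example}
It is not enough that the completion be finitely generated. Let $C$ be the group
of sixth roots of unity, let $\mathcal O$ be the localization of
$\Z[e^{2\pi i/3}]$ at a prime above $7$, and put $\Gamma=C\ltimes\mathcal O$.
Then $\Gamma$ is countable and residually finite, and $\hG=C\ltimes\Z_7$ is a
Frobenius group with two generators. By \cite{GH}, $\hG$ embeds in $C\amalg C$.
It is infinite, so it fixes no vertex of the standard tree. But $\Gamma$ is
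metabelian and not virtually cyclic, so it is neither cyclic nor a free product.
\end{example}

\end{document}
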